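\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}
\newcommand{\rI}{\mathrm I}
\newcommand{\cB}{\mathcal B}
\newcommand{\tB}{\widetilde{\mathcal B}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\tr}{tr}

\title{Instantons, Hasse invariants and the Floer homotopy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Instanton Floer homology is shown not to be the homology of a stable homotopy type, twisted or untwisted, over the configuration space of connections. For homology spheres the obstruction is present at every odd prime.
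\end{abstract}

\tableofcontents

\section{Introduction}

Floer homology is built in the image of Morse theory, and a Morse function determines a homotopy type, not only its homology. Floer asked whether the same is true in infinite dimensions \cite{Flo89}, and Cohen, Jones and Segal turned the question into a program \cite{CJS}. The program has succeeded in Seiberg--Witten theory \cite{Man} and in parts of symplectic geometry. For the Chern--Simons functional it meets two difficulties: the polarization of the configuration space may be non-trivial, and instantons bubble. The first has a general remedy in the twisted spectra of Douglas \cite{Dou}. The purpose of this paper is to show that, even with this remedy, there is no instanton Floer homotopy type over the configuration space.

\subsection*{Main Results}

Let $Y$ be an oriented integer homology sphere and $\cB$ the space of irreducible $\SU(2)$-connections on $Y$ modulo gauge. The Chern--Simons functional is real valued on an infinite cyclic cover $\tB$ of $\cB$, and its Morse theory produces $\Z$-graded, $8$-periodic groups $\rI_*(Y)$ \cite{Flo88}. The base point fibration gives a class $u\in H^4(\cB;\Z)$, which acts on Fr{\o}yshov's reduced group $\widehat\rI_*(Y)$, a subquotient of $\rI_*(Y;\Q)$ \cite{Fro}.

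A homotopy type assembled from flow lines remembers where the flow lines lie. The cohomology ring of $\tB$ therefore acts on its homology by cap product, with any coefficients. Gauge invariance makes this action compatible with the periodicity, and $u$ must act by the known operator. We call this package, with coefficients $\Z/p^a$ for all $a$, a \emph{cap structure} at the prime $p$ (Definition \ref{def-cap}). Our main result is the following.

\begin{introthm}\label{main}
Let $Y$ be an integer homology sphere with $\widehat\rI_*(Y)\neq0$, and let $p$ be an odd prime. Then $\rI_*(Y)$ has no cap structure at $p$.
\end{introthm}

\noindent
Section \ref{sec-main} derives Theorem \ref{main} from a statement about the topology of $\cB$, which is proved in Section \ref{sec-top}. The hypothesis holds whenever $\rI_d(Y;\Q)\ne0$ for some $d\equiv2,3 \pmod 4$. The precise meaning of the next statement is given in Subsection \ref{sub-cap}.

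\begin{introcor}\label{cor-main}
Such a homology sphere has no instanton Floer homotopy type over $\cB$. This remains true if twisted spectra or pro-spectra are allowed, if one localizes at an odd prime, or if the sphere spectrum is replaced by a ring spectrum with a ring map to $H\Z_{(p)}$, such as $MU$ or $ku$.
\end{introcor}

One might suspect that periodicity is the only culprit. This is not so. Classes of degree four act on Floer homology through moduli spaces in which no bubbling occurs, so their action is prescribed in advance.

\begin{introthm}\label{example}
For the Brieskorn sphere $\Sigma(2,3,7)$, two classes in $H^4(\tB;\F_3)$ act on $\rI_*(Y;\F_3)$ by operators which do not commute. The failure occurs among any four consecutive generators.
\end{introthm}

Admissible $\SO(3)$-bundles, the setting of the Atiyah--Floer isomorphism of \cite{DS,DFL}, carry a second obstruction, which makes no use of periodicity. Let $E$ be an admissible bundle on a closed oriented $3$-manifold $Y$, and let $\Sigma\subset Y$ be a connected oriented surface of genus $g\geq1$. The surface determines classes $\alpha,\beta,\gamma$ of degrees $2,4,6$ on the configuration space, and commuting operators on $\rI_*(Y,E)$. For an odd prime $p=2m+1$, the classes satisfy
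\begin{equation}\label{classical}
\alpha^p=\beta^m\alpha+2\beta^{m-1}\gamma \pmod p
\end{equation}
(Proposition \ref{steenrod}). The operators obey a different law. Put
\begin{equation}\label{def-H}
H_j(\beta):=\sum_{0\le 2i\le j}\frac{j!}{i!\,i!\,(j-2i)!}\,16^i\beta^{j-2i}.
\end{equation}
Modulo $p$, the polynomial $H_m$ is the Hasse invariant of the Seiberg--Witten curve $y^2=(x^2-\beta)^2-64$.

\begin{introthm}\label{hasse}
Suppose $w_2(E)$ is non-zero on $\Sigma$ and $p=2m+1\geq g$ is an odd prime. Then
\[
\alpha^p=H_m(\beta)\,\alpha+2H_{m-1}(\beta)\,\gamma \qquad\text{on }\ \rI_*(Y,E;\F_p).
\]
\end{introthm}

We call $(Y,E,\Sigma)$ \emph{extremal} if $g\geq2$ and $(4g-4,-8)$ is a joint eigenvalue of $(\alpha,\beta)$ on $\rI_*(Y,E;\C)$. This is the case when $Y$ is irreducible, $w_2(E)$ is non-zero on $\Sigma$, and $\Sigma$ minimizes the Thurston norm in its class and has genus at least two. (See \cite[Section 7]{KM}, in particular the proof of Theorem 7.21.)

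\begin{introthm}\label{admissible}
The operators $\alpha,\beta,\gamma$ on $\rI_*(Y,E;\F_p)$ violate \eqref{classical} in each of the following cases:
\begin{itemize}
\item[(i)] $(Y,E,\Sigma)$ is extremal, $p\equiv5$ or $7\pmod 8$, and $p$ does not divide $g-1$;
\item[(ii)] $p\geq5$ is any prime, $Y=S^1\times\Sigma$ with $g=(p-1)/2$, and $E$ is pulled back from the non-trivial bundle on $\Sigma$.
\end{itemize}
In these cases there is no Floer homotopy type over the configuration space, or over a covering of it, even after localization at $p$.
\end{introthm}

The Seiberg--Witten Floer homotopy type is usually presented as an equivariant spectrum. In Section \ref{sec-ext} we rule out this form of answer as well, without assuming any map to the configuration space.

\begin{introthm}\label{equivariant}
In case (i) of Theorem \ref{admissible}, there is no spectrum with an action of $S^1\times\SO(3)$ whose Borel cohomology with $\F_p$ coefficients is isomorphic to $\rI^*(Y,E;\F_p)$ as a graded module over $H^*(BS^1\times B\SO(3);\F_p)=\F_p[\alpha,\beta]$.
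\end{introthm}

These theorems do not settle every form of the Floer homotopy problem. Any graded group is the homology of a wedge of Moore spectra, so some compatibility has to be required, and we require compatibility with cap products. We prove nothing at the prime $2$, nor for framed instanton homology of rational homology spheres. We also do not exclude a refinement over a larger space which contains ideal instantons, in which the base point class no longer comes from an $\SO(3)$-bundle.

It has long been understood that bubbling interferes with cap products of high degree; see \cite{Don}. For monotone symplectic manifolds the effect is already visible in rational quantum cohomology, and one can still build homotopy types truncated below the bubbling range \cite{Bon}. In the instanton setting the rational cohomology of the configuration space is a free algebra, so no obstruction of this kind is visible over $\Q$. For the same reason our question is not decided by the recent comparisons of instanton and Heegaard Floer homology over $\C$ \cite{BLSY,Sut}.

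Our arguments rest on the eigenvalue theorems of Fr{\o}yshov \cite{Fro}, Mu\~noz \cite{Mun}, and Kronheimer and Mrowka \cite{KM}. Divisibility properties like Proposition \ref{divisible} were studied for gauge groups over $4$-complexes by Masbaum \cite{Mas}. The generating function in Section \ref{sec-hasse} deforms the one that Zagier used for the cohomology of the moduli space of stable bundles \cite{Zag}. Quantum corrections to Steenrod operations in symplectic geometry are studied in \cite{SeW}. The curve above comes from \cite{SW}.

\paragraph{Notations.} Throughout, $p=2m+1$ is an odd prime and $\Z_{(p)}$ is the localization of $\Z$ at $p$. A class on $\cB$ and its pullback to a covering space are denoted by the same letter. Operators associated to cohomology classes lower the homological grading.

\section{Floer homology groups}

\subsection{Homology spheres}\label{sub-zhs}

Let $Y$ be an oriented integer homology sphere. Then $\pi_1(\cB)=\Z$, and $\tB$ is the universal cover. There is a universal $\SO(3)$-bundle $\mathbb P$ over $\cB\times Y$. A generator of $\pi_1(\cB)$ corresponds to an $\SU(2)$-bundle on $S^1\times Y$ with $c_2=\pm1$. Hence
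\begin{equation}\label{p1-zhs}
p_1(\mathbb P)=u\times1+4\,\nu\times\omega,
\end{equation}
where $\nu$ generates $H^1(\cB;\Z)$ and $\omega$ generates $H^3(Y;\Z)$.

The Floer complex is generated by the critical points in $\tB$ of a perturbed Chern--Simons functional. It is free of finite rank in each degree. A generator $T$ of the deck group induces an automorphism $q$ of degree $8$. We use the following results of Fr{\o}yshov \cite{Fro}, in homological form.

\begin{prop}[\cite{Fro}]\label{froyshov}
The reduced group $\widehat\rI_d(Y)$ is a subquotient of $\rI_d(Y;\Q)$, and equals it if $d\equiv2,3\pmod4$. The class $u$ induces an operator of degree $-4$ on $\widehat\rI_*(Y)$, and $qu^2-64$ is nilpotent.
\end{prop}

Other conventions change $64$ by a sign or a power of two. Only the fact that it is a unit at $p$ will matter.

\subsection{Admissible bundles}\label{sub-adm}

Let $E$ be an admissible $\SO(3)$-bundle on $Y$, that is, $w_2(E)$ is non-zero on some closed oriented surface. Now $\cB$ denotes the irreducible connections on $E$ modulo determinant one gauge transformations, and $\mathbb P$ is again the universal bundle. The Floer groups $\rI_*(Y,E)$ are $\Z/8$-graded. When a $\Z$-grading is needed we repeat them periodically. The $\Z/4$-graded groups of \cite{DFL} are obtained from these by dividing by an involution $\iota$ of degree $4$.

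For a connected oriented surface $\Sigma\subset Y$, let $\sigma\in H^2(\Sigma)$ be the orientation class and $e_i$ a basis of $H^1(\Sigma)$. With coefficients in $\Z[\frac12]$, write
\begin{equation}\label{p1-adm}
p_1(\mathbb P)|_{\cB\times\Sigma}=\beta-2\alpha\,\sigma-4\psi,\qquad \psi=\sum_i\psi_i\,e_i,\qquad \psi^2=\gamma\,\sigma .
\end{equation}
In terms of Donaldson's $\mu$-map, $\alpha=2\mu(\Sigma)$ and $\beta=-4\mu(\mathrm{pt})$. These are the conventions of \cite{Mun,Tha}. The classes $\alpha,\beta,\psi_i$ define graded commuting operators on Floer homology over any $\Z[\frac12]$-algebra \cite{Don,KM}. The operator $\gamma$ is quadratic in the odd operators $\psi_i$, so it is nilpotent.

\subsection{Cap structures}\label{sub-cap}

\begin{definition}\label{def-cap}
Let $Y$ be a homology sphere. A \emph{cap structure} on $\rI_*(Y)$ at $p$ consists of the following.
\begin{itemize}
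\item[(i)] For each $a\geq1$, a graded action of the ring $H^*(\tB;\Z/p^a)$ on $\rI_*(Y;\Z/p^a)$ such that $y\circ q=q\circ T^*y$ for every class $y$.
\item[(ii)] An endomorphism $U$ of $\rI_*(Y;\Z_{(p)})$ of degree $-4$ which commutes with $q$. It is intertwined with the action of $u$ by reduction modulo each $p^a$, and it induces Fr{\o}yshov's operator on $\widehat\rI_*(Y)$.
\end{itemize}
\end{definition}

We explain why a homotopy type supplies such data. Let $\mathcal X$ be a parametrized spectrum, or a parametrized $H\Z_{(p)}$-module, over $\tB$. The homology of its total spectrum, with coefficients in any $\Z_{(p)}$-algebra $A$, is a module over $H^*(\tB;A)$. This cap product is natural in $A$ and in the base. Gauge invariance of $\mathcal X$ means that $T$ is covered by a self-equivalence of degree $8$.

By a \emph{Floer homotopy type over $\cB$} we mean a gauge invariant $\mathcal X$ whose homology is identified with Floer homology, naturally in the coefficients, so that the equivalence induces $q$ and the cap product with $u$ induces Fr{\o}yshov's operator. Naturality of the cap product then gives (i) and (ii).

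The variants in Corollary \ref{cor-main} reduce to this case. A module over a ring spectrum $R$ can be base changed along $R\to H\Z_{(p)}$. A twisted spectrum over $\cB$ in the sense of \cite{Dou} becomes a twisted $H\Z_{(p)}$-module. When the twisting comes from the polarization, all that remains of it is the spectral flow and the obstruction to orienting the determinant lines. The latter vanishes \cite{Don}, and the former says exactly that one has a gauge invariant module over $\tB$. Finally, for a system of such objects indexed by windows of the action or the index, as in \cite{CJS}, the homology in each degree stabilizes and the cap products pass to the limit. Thus Corollary \ref{cor-main} follows from Theorem \ref{main}.

For an admissible bundle we ask less. A Floer homotopy type over $\cB$, or over a covering of $\cB$, is only required to induce an action of $H^*(\cB;\F_p)$ on $\rI_*(Y,E;\F_p)$ in which $\alpha,\beta,\psi_i$ act by the operators of Subsection \ref{sub-adm}.

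\section{Proof of the Main Theorem}\label{sec-main}

In this section $Y$ is a homology sphere. The topological input is the following proposition, proved in Subsection \ref{sub-div}.

\begin{prop}\label{primitive}
Let $a\geq1$ and $j=(p^a-1)/2$. There is a class $z\in H^{4j}(\tB;\Z/p^a)$ such that
\[
T^*z=z+u^j .
\]
\end{prop}

\subsection{A trace identity}

\begin{prop}\label{valuation}
Suppose $\rI_*(Y)$ has a cap structure at $p$. Then for every $d$, all eigenvalues of $qU^2$ on $\rI_d(Y;\Q)$ have positive $p$-adic valuation.
\end{prop}

\begin{proof}
Let $F_d$ be the quotient of $\rI_d(Y;\Z_{(p)})$ by its torsion. Choose $b$ such that $p^b$ kills the torsion in every degree, which is possible by periodicity. Fix $a>b$ and put
\[
W_d:=p^b\,\rI_d(Y;\Z/p^a).
\]
By the universal coefficient theorem, multiplication by $p^b$ induces an isomorphism $F_d/p^{a-b}F_d\to W_d$. In particular $W_d$ is a free $\Z/p^{a-b}$-module of finite rank. The groups $W_d$ are preserved by $q$ and by the action of $H^*(\tB;\Z/p^a)$. Under this isomorphism $U$ corresponds to $u$.

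For $y\in H^{8k}(\tB;\Z/p^a)$, the operator $q^k\circ y$ has degree zero. Define
\[
\tau_d(y):=\tr\big(q^k\circ y\colon W_d\to W_d\big)\in\Z/p^{a-b}.
\]
Conjugating by $q$ and using $y\circ q=q\circ T^*y$ gives
\begin{equation}\label{tr1}
\tau_{d+8}(y)=\tau_d(T^*y).
\end{equation}

Now suppose $y=y'u$. Then $\tau_d(y)$ is the trace of the composite of $u\colon W_d\to W_{d-4}$ and $q^k\circ y'\colon W_{d-4}\to W_d$. Composing in the other order does not change the trace. Moreover $u$ commutes with $y'$, and it commutes with $q$ because $T^*u=u$. Hence $\tau_d(y)=\tau_{d-4}(y)$ for all $d$. Applying this twice and using \eqref{tr1}, we find
\begin{equation}\label{tr2}
\tau_d(T^*y-y)=0\qquad\text{whenever $y$ is a multiple of $u$.}
\end{equation}

Let $z$ and $j$ be as in Proposition \ref{primitive}. For $2k>j$, apply \eqref{tr2} to $y=zu^{2k-j}$. Since $T^*y-y=u^{2k}$, we obtain
\begin{equation}\label{tr3}
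\tr\big((qU^2)^k\colon F_d\to F_d\big)\equiv0\pmod{p^{a-b}}\qquad\text{for all }k>j/2.
\end{equation}

The eigenvalues $\lambda\in\overline\Q_p$ of $qU^2$ on $F_d$ are integral over $\Z_p$. As $n\to\infty$, the power $\lambda^{n!}$ converges to $1$ if $\lambda$ is a unit, and to $0$ otherwise. So for $k=n!$ the trace in \eqref{tr3} converges $p$-adically to the number $r$ of unit eigenvalues, counted with multiplicity. Thus $p^{a-b}$ divides $r$. Since $a$ is arbitrary, $r=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose a cap structure exists, and choose $d$ with $\widehat\rI_d(Y)\ne0$. By Proposition \ref{froyshov} and Definition \ref{def-cap}(ii), $64$ is an eigenvalue of $qU^2$ on a subquotient of $\rI_d(Y;\Q)$. It is therefore an eigenvalue on $\rI_d(Y;\Q)$. As $p$ is odd, this contradicts Proposition \ref{valuation}.
\end{proof}

\subsection{Four generators}

\begin{proof}[Proof of Theorem \ref{example}]
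The sphere $\Sigma(2,3,7)$ has two irreducible flat connections. They are non-degenerate, and for a suitable orientation their gradings are $3$ and $7$ modulo $8$ \cite{FS}. The Floer complex thus has one generator $x_d\in\tB$ for each $d\equiv3\pmod4$, with $Tx_d=x_{d+8}$, and zero differential.

Choose a small perturbation making the moduli spaces regular. The trajectories from $x_d$ to $x_{d-4}$ form a $4$-manifold, whose quotient $N_d$ by translation is a closed oriented $3$-manifold. Indeed, there are no generators of intermediate degree, breaking along the trivial connection requires dimension at least $5$, and bubbling requires dimension at least $8$. The trajectories sweep out a class
\[
n_d\in H_4(\tB,\{x_d,x_{d-4}\};\Z)=H_4(\tB;\Z),\qquad T_*n_d=n_{d+8}.
\]
A class $y\in H^4(\tB;\F_3)$ acts by $x_d\mapsto y_d\,x_{d-4}$, where $y_d:=\langle y,n_d\rangle$. For $y=u$ this is the operator of Proposition \ref{froyshov}, so each $u_d$ is non-zero in $\F_3$.

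Take $z$ from Proposition \ref{primitive} with $p=3$ and $a=1$. Then $u_{d+8}=u_d$ and $z_{d+8}=z_d+u_d$. The ratios $r_d:=z_d/u_d$ therefore satisfy $r_{d+8}=r_d+1$. On the other hand, $zu$ and $uz$ agree on $x_d$ if and only if $r_d=r_{d-4}$. They cannot agree on both $x_{d+8}$ and $x_{d+4}$. This involves only the generators $x_{d+8},x_{d+4},x_d,x_{d-4}$.
\end{proof}

\section{Topology of the configuration space}\label{sec-top}

\subsection{Divisibility}\label{sub-div}

\begin{lemma}\label{bott}Let $Z$ have the homotopy type of a CW complex and let $\eta\in\widetilde K(S^3\wedge Z_+)$. For $n\geq2$, the class $c_n(\eta)$ is divisible by $n-1$ in $H^{2n}(S^3\wedge Z_+;\Z)$.
\end{lemma}

\begin{proof}
By Bott periodicity, $\eta=\mathfrak b\times\xi$, where $\mathfrak b$ generates $\widetilde K(S^2)$ and $\xi\in\widetilde K(S^1\wedge Z_+)$. The class $\xi$ is classified by a map from $Z$ to the infinite unitary group. We may therefore assume that $Z$ is this group, whose cohomology is torsion free.

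Cup products vanish on a suspension, so there $\mathrm{ch}_n=(-1)^{n-1}c_n/(n-1)!$. Let $s$ be the generator $\mathrm{ch}(\mathfrak b)$ of $H^2(S^2;\Z)$. From $\mathrm{ch}_n(\mathfrak b\times\xi)=s\times\mathrm{ch}_{n-1}(\xi)$ we get
\[
c_n(\mathfrak b\times\xi)=-(n-1)\,s\times c_{n-1}(\xi).
\]
This holds rationally, and hence integrally.
\end{proof}

\begin{prop}\label{divisible}
Let $Y$ be a homology sphere. For every $j\geq0$, the class $u^j\nu$ is divisible by $2j+1$ in $H^{4j+1}(\cB;\Z_{(p)})$.
\end{prop}

\begin{proof}
Let $V=\mathbb P\otimes\C$, and let $V_0$ be the pullback to $\cB\times Y$ of $V|_{\cB\times\{\mathrm{pt}\}}$. The difference $\eta=V-V_0$ lies in the direct summand $\widetilde K(Y\wedge\cB_+)$ of $K(\cB\times Y)$. A degree one map $Y\to S^3$ is a homotopy equivalence after one suspension. It therefore identifies the $K$-theory and the cohomology of $Y\wedge\cB_+$ with those of $S^3\wedge\cB_+$, and Lemma \ref{bott} applies to $\eta$.

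The odd Chern classes of $V$ are $2$-torsion. With coefficients in $\Z_{(p)}$, equation \eqref{p1-zhs} gives
\[
c(\eta)=\frac{1-u-4\,\nu\times\omega}{1-u}=1-4\sum_{j\ge0}u^j\nu\times\omega .
\]
Thus $4u^j\nu\times\omega=-c_{2j+2}(\eta)$ is divisible by $2j+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{primitive}]
With coefficients in $\Z/p^a$, the Wang sequence of the covering reads
\[
H^{4j}(\tB)\xrightarrow{\ T^*-1\ }H^{4j}(\tB)\xrightarrow{\ \delta\ }H^{4j+1}(\cB).
\]
The map $\delta$ is linear over $H^*(\cB)$ and $\delta(1)=\pm\nu$. Since $2j+1=p^a$, Proposition \ref{divisible} gives $\delta(u^j)=\pm u^j\nu=0$. So $u^j$ lies in the image of $T^*-1$.
\end{proof}

\subsection{The classical Frobenius relation}

\begin{prop}\label{steenrod}
In the setting of Subsection \ref{sub-adm}, the relation \eqref{classical} holds in $H^{2p}(\cB;\F_p)$.
\end{prop}

\begin{proof}
The ring $H^*(B\SO(3);\F_p)$ embeds in $H^*(B\SO(2);\F_p)$, with $p_1$ going to the square of the generator. Hence the first Steenrod power satisfies $P^1p_1=2p_1^{m+1}$. We apply this to \eqref{p1-adm} and compare the coefficients of $\sigma$.

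Since $P^1$ vanishes on $H^*(\Sigma;\F_p)$ and $\alpha$ has degree two, the left side contributes $-2\alpha^p$. The right side contributes
\[
2(m+1)\beta^m(-2\alpha)+2\binom{m+1}{2}\beta^{m-1}\cdot16\gamma .
\]
Modulo $p$ we have $2(m+1)\equiv1$ and $16m(m+1)\equiv-4$. Therefore $-2\alpha^p=-2\beta^m\alpha-4\beta^{m-1}\gamma$.
\end{proof}

\section{The Frobenius relation in Floer homology}\label{sec-hasse}

\subsection{The product manifold}

Let $\mathbb V_g$ be the Floer homology of $S^1\times\Sigma$, for the pullback of the non-trivial bundle on $\Sigma$, with coefficients in $\Z_{(p)}$. Let $v\in\mathbb V_g$ be the relative invariant of $D^2\times\Sigma$. Write $M_g$ for the moduli space of flat connections on the non-trivial bundle over $\Sigma$.

Introduce a variable $\Lambda$ of degree $4$. Define homogeneous polynomials $\zeta_k\in\Z[\alpha,\beta,\gamma,\Lambda]$ by $\zeta_0=1$, $\zeta_k=0$ for $k<0$, and
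\begin{equation}\label{recursion}
\zeta_{k+1}=\alpha\zeta_k+k^2\big(\beta+(-1)^k\Lambda\big)\zeta_{k-1}+2k(k-1)\gamma\,\zeta_{k-2}.
\end{equation}

\begin{prop}\label{product}
The module $\mathbb V_g$ has the following properties.
\begin{itemize}
\item[(i)] It is torsion free.
\item[(ii)] For $k\geq g$, the operator $\zeta_k(\alpha,\beta,\gamma,8)$ vanishes on one eigenspace of $\iota$, and $\zeta_k(\alpha,\beta,\gamma,-8)$ vanishes on the other.
\item[(iii)] There are a linear map $\epsilon\colon\mathbb V_g\to\Z_{(p)}$ and a unit $c\in\Z_{(p)}$ with the following property. For homogeneous $f\in\Z[\alpha,\beta,\gamma]$, we have $\epsilon(fv)=0$ if $\deg f<6g-6$, and $\epsilon(fv)=c\,\langle f,[M_g]\rangle$ if $\deg f=6g-6$.
\end{itemize}
\end{prop}

\begin{proof}
Since $\iota$ has degree $4$, each graded piece of $\mathbb V_g$ is isomorphic to a graded piece of the $\Z/4$-graded group. By the Atiyah--Floer isomorphism for the identity map \cite{DS}, \cite[Corollary 2]{DFL}, the latter is the homology of $M_g$. This is torsion free \cite{AB}, which proves (i).

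Mu\~noz \cite{Mun} proves that $\zeta_k(\alpha,\beta,\gamma,8)$ vanishes for $k\geq g$ in the $\Z/4$-graded Floer ring over $\C$, which is one eigenspace of $\iota$. Multiplying the piece of degree $d$ by $e^{2\pi id/8}$ exchanges the two eigenspaces. It conjugates $(\alpha,\beta,\gamma)$ to $(\lambda\alpha,\lambda^2\beta,\lambda^3\gamma)$, where $\lambda^2=-1$. By homogeneity this has the effect of replacing $\Lambda$ by $-\Lambda$. So (ii) holds over $\C$, and by (i) it holds over $\Z_{(p)}$.

For (iii), let $\epsilon$ be the pairing with the relative invariant of a second copy of $D^2\times\Sigma$. Then $\epsilon(fv)$ is a Donaldson invariant of $S^2\times\Sigma$. The moduli space of lowest energy is $M_g$, and those of smaller dimension are empty; see \cite{Mun}. The constant $c$ accounts for conventions, and is a power of two up to sign.
\end{proof}

\subsection{Reduction modulo $p$}

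\begin{lemma}\label{zeta-p}
For either sign, $\zeta_p(\alpha,\beta,\gamma,\pm8)\equiv\alpha^p-H_m(\beta)\alpha-2H_{m-1}(\beta)\gamma\pmod p$.
\end{lemma}

\begin{proof}
Let $\mathcal E(t)$ and $\mathcal O(t)$ be the even and odd parts of $\sum_k\zeta_kt^k/k!$. Put $A=\beta-\Lambda$, $B=\beta+\Lambda$ and $h=\alpha+2\gamma t^2$. Separating \eqref{recursion} according to the parity of $k$ gives
\[
(1-At^2)\mathcal E'-At\,\mathcal E=h\,\mathcal O,\qquad (1-Bt^2)\mathcal O'-Bt\,\mathcal O=h\,\mathcal E .
\]
Set $e=\sqrt{1-At^2}\,\mathcal E$, $o=\sqrt{1-Bt^2}\,\mathcal O$ and $y=\sqrt{(1-At^2)(1-Bt^2)}$. The equations become $e'=ho/y$ and $o'=he/y$, with $e(0)=1$ and $o(0)=0$. Hence
\begin{equation}\label{genfun}
\mathcal O(t)=\frac{\sinh S(t)}{\sqrt{1-Bt^2}},\qquad S(t):=\int_0^t\frac{\alpha+2\gamma s^2}{y(s)}\,ds .
\end{equation}

Now let $\Lambda=\pm8$. Then $y^2=(1-\beta t^2)^2-64t^4$, and
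\begin{equation}\label{invy}
\frac1y=\sum_{i\ge0}\binom{2i}{i}\frac{16^i\,t^{4i}}{(1-\beta t^2)^{2i+1}}=\sum_{j\geq0}H_j(\beta)\,t^{2j}.
\end{equation}
With $H_{-1}=0$, it follows that
\[
S=\sum_{j\geq0}\big(H_j\alpha+2H_{j-1}\gamma\big)\frac{t^{2j+1}}{2j+1}.
\]

The series $(1-Bt^2)^{-1/2}$ has coefficients in $\Z[\frac12][\beta]$. In the coefficient of $t^p$ in \eqref{genfun}, exactly two terms can fail to be $p$-integral. One is $\alpha^p/p!$, coming from $S^p/p!$. The other is $(H_m\alpha+2H_{m-1}\gamma)/p$, coming from $S$ itself. Multiplying by $p!$ and using $(p-1)!\equiv-1$ proves the lemma.
\end{proof}

This also identifies $H_m$ with a Hasse invariant. Put $f(t)=(1-\beta t^2)^2-64t^4$. Modulo $p$ and $t^p$ we have $f^{m}\equiv f^{-1/2}$. By \eqref{invy}, $H_m$ is therefore congruent to the coefficient of $t^{p-1}$ in $f^m$. That coefficient is the Hasse invariant of the curve $y^2=f(t)$, and the substitution $x=1/t$ transforms this curve into the one in the introduction.

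\begin{proof}[Proof of Theorem \ref{hasse}]
Let $\Phi=\alpha^p-H_m\alpha-2H_{m-1}\gamma$. Since $p\geq g$, Proposition \ref{product}(ii) and Lemma \ref{zeta-p} show that $\Phi v\in p\mathbb V_g$.

Removing a tubular neighborhood of $\{\frac12\}\times\Sigma$ from $[0,1]\times Y$ gives a cobordism $W$ from $Y\sqcup(S^1\times\Sigma)$ to $Y$. Gluing $D^2\times\Sigma$ back in restores the product cobordism. The composition law for cobordism maps, used as in \cite[Section 7]{KM}, gives
\[
\rI(W)(x\otimes fv)=f\cdot x
\]
for every $x\in\rI_*(Y,E;\F_p)$ and every polynomial $f$ in $\alpha,\beta,\gamma$. Taking $f=\Phi$ gives $\Phi\cdot x=0$.
\end{proof}

\subsection{Proof of Theorem \ref{admissible}}

Write $R=\alpha^p-\beta^m\alpha-2\beta^{m-1}\gamma$. By Proposition \ref{steenrod}, the last assertion of the theorem follows once we show that $R$ acts non-trivially.

\begin{lemma}\label{eigen}
Let $(Y,E,\Sigma)$ be extremal. If $f\in\F_p[\alpha,\beta,\gamma]$ annihilates $\rI_*(Y,E;\F_p)$, then $f(4g-4,-8,0)=0$.
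\end{lemma}

\begin{proof}
Let $F$ be the quotient of the $\Z/8$-graded module $\rI_*(Y,E;\Z_{(p)})$ by its torsion. The joint eigenvalue $(4g-4,-8)$ is rational, and $\gamma$ is nilpotent and commutes with $\alpha$ and $\beta$. So there is an element $x\in F\setminus pF$ with
\[
\alpha x=(4g-4)x,\qquad \beta x=-8x,\qquad \gamma x=0 .
\]
By the universal coefficient theorem, $F/pF$ is a subquotient of $\rI_*(Y,E;\F_p)$ as a module over these operators. Hence $f$ kills the non-zero image of $x$ in $F/pF$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{admissible}]
In case (i), $-2$ is not a square modulo $p$, so $(-8)^m\equiv-1$. Then
\[
R(4g-4,-8,0)\equiv2(4g-4)\not\equiv0\pmod p,
\]
and Lemma \ref{eigen} applies.

In case (ii) we have $g=m\geq2$. By Theorem \ref{hasse}, $R$ acts on $\mathbb V_g/p\mathbb V_g$ as
\[
L:=(H_m-\beta^m)\alpha+2(H_{m-1}-\beta^{m-1})\gamma .
\]
By \eqref{def-H}, the homogeneous part of $L$ of highest degree is
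\[
L_0=16(m-1)\big(m\,\beta^{m-2}\alpha+2(m-2)\beta^{m-3}\gamma\big),
\]
where the second term is absent if $m=2$. The product $L_0\,\alpha^{m-2}\beta$ has degree $6g-6$. Thaddeus's formula \cite{Tha} gives
\begin{align*}
\langle\alpha^{g-1}\beta^{g-1},[M_g]\rangle&=(-1)^{g-1}2^{2g-2}(g-1)!,\\
\langle\alpha^{g-2}\beta^{g-2}\gamma,[M_g]\rangle&=(-1)^{g}2^{2g-3}\,g\,(g-2)!.
\end{align*}
The lower order terms of $L$ do not contribute, by Proposition \ref{product}(iii). Therefore
\begin{align*}
\epsilon\big(L\,\alpha^{m-2}\beta\,v\big)
&=c\,(-1)^{m-1}\,16(m-1)\,2^{2m-2}(m-2)!\,\big(m(m-1)-m(m-2)\big)\\
&=c\,(-1)^{m-1}2^{2m+2}\,m! .
\end{align*}
This is a unit at $p$. So $L$, and hence $R$, is non-zero on $\mathbb V_g/p\mathbb V_g=\rI_*(Y,E;\F_p)$.
\end{proof}

\section{Extension to equivariant spectra}\label{sec-ext}

Theorem \ref{admissible} uses a relation in the cohomology of $\cB$. The ring $\F_p[\alpha,\beta]$ has no relations, but for an untwisted spectrum the Steenrod operations take their place. They act on this ring by
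\begin{equation}\label{total}
\sum_is^iP^i(\alpha)=\alpha\,(1+s\alpha^{p-1}),\qquad \sum_is^iP^i(\beta)=\beta\,(1+s\beta^m)^2 .
\end{equation}
The Borel cohomology of a spectrum with an action of $S^1\times\SO(3)$ carries Steenrod operations satisfying the Cartan formula. Theorem \ref{equivariant} is thus a consequence of the following statement. It applies equally to pro-spectra whose cohomology stabilizes in each degree.

\begin{prop}
In case (i) of Theorem \ref{admissible}, there are no additive operations $P^i$ on the $\Z$-graded group $\rI^*(Y,E;\F_p)$ such that $P^0$ is the identity and
\[
P^i(fx)=\sum_{k=0}^iP^k(f)\,P^{i-k}(x)\qquad\text{for all }f\in\F_p[\alpha,\beta]\text{ and all }x.
\]
\end{prop}

\begin{proof}
Suppose such operations exist. Let $J\subset\F_p[\alpha,\beta]$ be the annihilator of $\rI^*(Y,E;\F_p)$. It is a homogeneous ideal, and by duality it is also the annihilator of Floer homology. If $f\in J$, then the displayed formula and induction on $i$ show that $P^i(f)\in J$ for all $i$.

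The $\Z/8$-graded Floer group has finite dimension. For large $N$, the $N+1$ operators $\alpha^{2i}\beta^{N-i}$ on it are therefore linearly dependent. This gives a non-zero polynomial $\varphi$ of degree at most $N$ such that
\[
f:=\beta^N\varphi(\alpha^2/\beta)\in J .
\]
Put $a=4g-4$ and $b=-8$. Both are non-zero in $\F_p$, with $a^{p-1}=1$ and $b^m=-1$. By Lemma \ref{eigen}, every $P^i(f)$ vanishes at $(a,b)$. The total Steenrod operation is a ring homomorphism, so \eqref{total} gives
\[
0=\sum_is^iP^i(f)(a,b)=b^N(1-s)^{2N}\,\varphi\!\left(\frac{a^2}{b}\Big(\frac{1+s}{1-s}\Big)^{2}\right)
\]
in $\F_p(s)$. The argument of $\varphi$ is a non-constant rational function of $s$. Hence $\varphi=0$, a contradiction.
\end{proof}

\begin{thebibliography}{BLSY26}

\bibitem[AB83]{AB} M. F. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983), 523--615.

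\bibitem[BLSY26]{BLSY} J. Baldwin, Z. Li, S. Sivek and F. Ye, \emph{A spectral sequence from knot Floer homology to instanton knot homology}, arXiv:2612.26867.

\bibitem[Bon25]{Bon} C. Bonciocat, \emph{Floer homotopy theory for monotone Lagrangians}, preprint, 2025.

\bibitem[CJS95]{CJS} R. L. Cohen, J. D. S. Jones and G. B. Segal, \emph{Floer's infinite-dimensional Morse theory and homotopy theory}, The Floer memorial volume, Birkh\"auser, 1995, 297--325.

\bibitem[DFL21]{DFL} A. Daemi, K. Fukaya and M. Lipyanskiy, \emph{Lagrangians, SO(3)-instantons and the Atiyah--Floer conjecture}, preprint, 2021.

\bibitem[Don02]{Don} S. K. Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge University Press, 2002.

\bibitem[DS94]{DS} S. Dostoglou and D. Salamon, \emph{Self-dual instantons and holomorphic curves}, Ann. of Math. 139 (1994), 581--640.

\bibitem[Dou05]{Dou} C. L. Douglas, \emph{Twisted parametrized stable homotopy theory}, preprint, 2005.

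\bibitem[FS90]{FS} R. Fintushel and R. Stern, \emph{Instanton homology of Seifert fibred homology three spheres}, Proc. London Math. Soc. 61 (1990), 109--137.

\bibitem[Flo88]{Flo88} A. Floer, \emph{An instanton-invariant for 3-manifolds}, Comm. Math. Phys. 118 (1988), 215--240.

\bibitem[Flo89]{Flo89} A. Floer, \emph{Witten's complex and infinite-dimensional Morse theory}, J. Differential Geom. 30 (1989), 207--221.

\bibitem[Fr{\o}02]{Fro} K. A. Fr{\o}yshov, \emph{Equivariant aspects of Yang--Mills Floer theory}, Topology 41 (2002), 525--552.

\bibitem[KM10]{KM} P. Kronheimer and T. Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. 84 (2010), 301--364.

\bibitem[Man03]{Man} C. Manolescu, \emph{Seiberg--Witten--Floer stable homotopy type of three-manifolds with $b_1=0$}, Geom. Topol. 7 (2003), 889--932.

\bibitem[Mas91]{Mas} G. Masbaum, \emph{On the cohomology of the classifying space of the gauge group over some 4-complexes}, Bull. Soc. Math. France 119 (1991), 1--31.

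\bibitem[Mu\~n99]{Mun} V. Mu\~noz, \emph{Ring structure of the Floer cohomology of $\Sigma\times S^1$}, Topology 38 (1999), 517--528.

\bibitem[SW94]{SW} N. Seiberg and E. Witten, \emph{Electric-magnetic duality, monopole condensation, and confinement in $N=2$ supersymmetric Yang--Mills theory}, Nuclear Phys. B 426 (1994), 19--52.

\bibitem[SeW22]{SeW} P. Seidel and N. Wilkins, \emph{Covariant constancy of quantum Steenrod operations}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem[Sut26]{Sut} \emph{Sutured instanton homology is isomorphic to sutured Heegaard Floer homology}, arXiv:2612.38353.

\bibitem[Tha92]{Tha} M. Thaddeus, \emph{Conformal field theory and the cohomology of the moduli space of stable bundles}, J. Differential Geom. 35 (1992), 131--149.

\bibitem[Zag95]{Zag} D. Zagier, \emph{On the cohomology of moduli spaces of rank two vector bundles over curves}, The moduli space of curves, Birkh\"auser, 1995, 533--563.

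\end{thebibliography}

\end{document}
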